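\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{definition*}{Definition}
\newtheorem*{remark*}{Remark}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\grad}{\operatorname{grad}}

\begin{document}

\title{\textsc{On Lorentzian four-manifolds without weakly closed geodesics}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent A geodesic is weakly closed if it returns to its starting point with the same direction, though possibly with a different speed. Every compact Lorentzian surface contains such a geodesic, and so do the published examples of compact Lorentzian manifolds without periodic geodesics. We construct smooth Lorentzian metrics on closed four-manifolds which have no weakly closed geodesic of any causal type. The construction involves compact light-like hypersurfaces whose induced connection differs locally from a Riemannian one only in the light-like direction. We also prove that no four-dimensional example can come from a left-invariant metric on a Lie group.
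\end{abstract}

\section{Introduction}

We study the geodesics of compact Lorentzian manifolds\footnote{Manifolds are connected and have empty boundary. Everything is of class $C^\infty$, geodesics are non-constant and affinely parametrized, and a Lorentzian metric has one negative direction.} $(\M,g)$. By the theorem of Lyusternik and Fet, a compact Riemannian manifold always contains a closed geodesic. Whether this remains true in Lorentzian signature is Question 9.1.1 in the list of Burns and Matveev \cite{BM}. The question can be read in two ways, because a light-like geodesic may run through one and the same loop again and again while its velocity is rescaled at each passage. Such a geodesic is not periodic, but its image is a closed curve.

Galloway \cite{Ga} proved that every compact Lorentzian surface contains a geodesic which is closed in this wider sense, and Suhr \cite{Su} showed that there are at least two. In higher dimensions there are existence theorems under additional hypotheses, for instance in the presence of a Killing field which is time-like somewhere \cite{FJP}. In the other direction, Allout, Belkacem and Zeghib \cite{ABZ} found left-invariant Lorentzian metrics on Lie groups whose compact quotients have no periodic geodesic. These quotients do, however, contain infinitely many light-like geodesics with closed image. The example in \cite{ABZ} which avoids such geodesics as well is not Lorentzian, and neither is the recent geodesically complete example of Allout and Chaib \cite{AC}, which has signature $(2,4)$. This leaves the question whether a compact space-time must contain a geodesic with closed image.

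The purpose of this paper is to answer that question in dimension four, the dimension of general relativity. The answer is negative. We also show that in this dimension it cannot be obtained from left-invariant metrics, which are the source of the examples in \cite{ABZ,AC}.

One step of our proof uses an idea from Schliebner's work on the first Betti number of Lorentzian manifolds with a parallel light-like vector field \cite{Sch}. The light-like direction $V$ of a totally geodesic light-like hypersurface defines a Riemannian flow. If the screen bundle has a \textit{horizontal} and \textit{integrable} realization, then the induced connection differs from the Levi-Civita connection of a Riemannian metric by a tensor with values in $\R V$. In \cite{Sch} this tensor is harmless, since the Ricci curvature along the hypersurface does not see it. Geodesics do see it: it makes them drift along $V$. We construct compact hypersurfaces, called \textit{walls}, in which this drift keeps geodesics from closing up (Lemma~\ref{LemWall}). Each wall can be crossed by a given geodesic in one direction only, even if the geodesic is space-like. Five walls then confine a closed geodesic to one of five slabs (Lemma~\ref{LemConfine}), where we exclude it by monotonicity and by the maximum principle (Lemma~\ref{LemSpiral} and Proposition~\ref{PropSlab}). The use of the group $\mathrm{Sol}$, and of a momentum which is monotone along its geodesics, is taken from \cite{ABZ,AC}.

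\begin{definition*}
A geodesic $\gamma:[0,1]\to\M$ is {\rm weakly closed} with {\rm multiplier} $\lambda>0$ if $\gamma(1)=\gamma(0)$ and $\dot\gamma(1)=\lambda\dot\gamma(0)$. It is {\rm closed} if $\lambda=1$.
\end{definition*}

For $A\in\mathrm{SL}_2(\Z)$ we write $\T^3_A$ for the mapping torus of $A:\T^2\to\T^2$.

\begin{maintheorem}
In dimension four the following holds.
\begin{itemize}
\item[(i)] For every $A\in\mathrm{SL}_2(\Z)$ with $\operatorname{tr}A>2$, the closed manifold $\T^3_A\times S^1$ carries a smooth time-orientable Lorentzian metric without any weakly closed geodesic.
\item[(ii)] If $G$ is a connected four-dimensional Lie group with a left-invariant Lorentzian metric and $\Gamma\subset G$ is a cocompact lattice, then $\Gamma\backslash G$ contains a weakly closed geodesic.
\end{itemize}
\end{maintheorem}

\begin{remark*}
The metrics in (i) are geodesically incomplete, see Section~\ref{SecProof}. So we do not decide whether a complete compact Lorentzian manifold must contain a closed geodesic \cite[Problem 1.2]{AC}. Nor do we decide whether weakly closed geodesics always exist in dimension three.
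\end{remark*}

\section{Preliminaries}

\subsection{Weakly closed geodesics}

Let $\gamma$ be weakly closed with multiplier $\lambda$. Since $g(\dot\gamma,\dot\gamma)$ is constant, $\lambda\neq1$ forces $\gamma$ to be light-like. The geodesic extends beyond both ends of $[0,1]$, and the extension retraces the same loop. Hence the usual first and second derivative tests apply to an extremum of a function along $\gamma$, also if it is attained at an end point.

We will use the Hamiltonian description of geodesics. If $H(\alpha)=\frac12g^{-1}(\alpha,\alpha)$ on $T^*\M$, then the momentum $\alpha=g(\dot\gamma,\cdot)$ of a geodesic solves Hamilton's equations for $H$, and $2H=g(\dot\gamma,\dot\gamma)$. For a weakly closed geodesic we have $\alpha(1)=\lambda\alpha(0)$.

\subsection{Light-like hypersurfaces and screens}

Let $L$ be a totally geodesic light-like hypersurface and $V$ a nowhere vanishing light-like vector field tangent to $L$. A \textit{screen} is a complement $\mathbb S$ of $\R V$ in $TL$. It is \textit{horizontal} if the flow of $V$ preserves it. If $x$ is a function on $L$ with $dx(V)=1$, then $\mathbb S=\ker dx$ is a horizontal and integrable screen, and
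$$h:=g|_L+dx^2$$
is the associated Riemannian metric. The following comparison is the one behind \cite[Lemma 2]{Sch}, where $V$ is parallel. We need it without that assumption.

\begin{lemma}\label{LemScreen}
On $L$ we have $\nabla^g-\nabla^h=\mathcal B\otimes V$ for a symmetric tensor $\mathcal B$. If $L=Q\times\R$ and $V=\partial_x$, then $g|_L$ is the pull-back of a Riemannian metric on $Q$. Every geodesic $\gamma$ in $L$ projects to a geodesic or to a point of $Q$, and
$$\ddot x=-\mathcal B(\dot\gamma,\dot\gamma).$$
\end{lemma}

\begin{proof}
The connection induced by $\nabla^g$ on $L$ is torsion-free and $g|_L$ is parallel for it. It therefore preserves the kernel $\R V$ of $g|_L$, and so $\mathcal L_V(g|_L)=0$. Thus $h$ is locally the Riemannian product of a transversal metric with $dx^2$, and $g|_L$ is parallel for $\nabla^h$ as well. Put $C:=\nabla^g-\nabla^h$. The tensor $g(C(U_1,U_2),U_3)$ on $L$ is symmetric in $U_1,U_2$ and skew-symmetric in $U_2,U_3$, so it vanishes. Hence $C$ takes values in $\R V$. The other assertions are the two components of the equation $\nabla^h_{\dot\gamma}\dot\gamma=-\mathcal B(\dot\gamma,\dot\gamma)V$.
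\end{proof}

\subsection{Mapping tori of hyperbolic matrices}

Fix $A\in\mathrm{SL}_2(\Z)$ with eigenvalues $e^{\pm T}$, $T>0$. Choose linear coordinates $(x,v)$ on $\R^2$ in which $A=\operatorname{diag}(e^{-T},e^{T})$, and let $\Lambda$ be the integer lattice written in these coordinates. For $\ell>0$ let $\M\cong\T^3_A\times S^1$ be the quotient of $\R^4\ni(y,t,x,v)$ by the group generated by the translations in $\Lambda$ and by
$$(y,t,x,v)\mapsto(y,\,t+T,\,e^{-T}x,\,e^{T}v),\qquad (y,t,x,v)\mapsto(y+\ell,\,t,\,x,\,v).$$
The one-form $dt$ and the frame
$$\partial_y,\qquad \partial_t,\qquad X:=e^{-t}\partial_x,\qquad Y:=e^{t}\partial_v$$
descend to $\M$. On each level set of $y$, the flow of $X$ is Carri\`ere's example of a Riemannian flow which is not isometric \cite{Ca}.

\begin{lemma}\label{LemLines}
A curve in $\M$ whose velocity is a nowhere vanishing multiple of $X$ is not closed. The same holds for $Y$.
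\end{lemma}

\begin{proof}
Along a lift of the curve, $y$ and $t$ are constant and the displacement is a non-zero eigenvector of $A$. If the curve were closed, this vector would lie in $\Lambda$. But the eigenvalues of $A$ are irrational.
\end{proof}

\section{Main Results}

The metric will depend on three functions of $y$, which we choose first. Throughout, $J:=(-1,1)$, a prime denotes $d/dy$ or the derivative of a function of one variable, and
$$s:=\sin\theta,\qquad c:=\cos\theta.$$

\begin{lemma}\label{LemFunctions}
There are $\varepsilon>0$, $\ell>2+2\varepsilon$ and smooth functions $f,k:\R/\ell\Z\to\R$ and $\theta:\R/\ell\Z\to\R/2\pi\Z$ with the following properties.
\begin{itemize}
\item[(a)] $f>0$ on $J$, $f=0$ outside $J$, and $f'<1$.
\item[(b)] $k>0$ everywhere, and $k'<0$ outside $J$.
\item[(c)] $\theta=0$ on $J$. The zeros of $s$ outside $J$ are the five points $\pm1$, $\pm(1+\varepsilon)$ and $\ell/2$. We have $c=1$ at the first four and $c=-1$ at the last.
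\item[(d)] Let $I$ be one of the four open intervals into which these points divide the complement of $J$. Then $|\theta'|\neq|c|$ on $I$, and each of the sets $I\cap\{c>0\}$ and $I\cap\{c<0\}$ is an interval or empty.
\end{itemize}
\end{lemma}

\begin{proof}
Choose a smooth $\psi:\R\to\R$ such that
\begin{gather*}
\psi=0\text{ on }(-\infty,0],\qquad \psi<0\text{ and }|\psi'|<1\text{ on }(0,1),\\
\psi(1)=0,\qquad\psi'(1)=1,\qquad\psi''(1)>0,\\
\psi'>1\text{ on }(1,\infty),\qquad\psi'=2\text{ on }[2,\infty).
\end{gather*}
For instance, let $\psi'$ be slightly negative on most of $(0,1)$ and rise to $1$ near the right end, in such a way that its integral over $(0,1)$ is zero. For $r\in(0,1)$ we then have $|\psi(r)|\le1-r$ and $1-|\psi'(r)|\ge c_0(1-r)$, with some $c_0>0$. Take $\varepsilon\in(0,1)$ with $\varepsilon^2<2c_0$ and $\varepsilon\psi(2)<\pi$. Then
\begin{equation}\label{E-psi}
\cos(\varepsilon\psi(r))\ge1-\tfrac12\varepsilon^2(1-r)^2>|\psi'(r)|\qquad\text{for }0<r<1.
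\end{equation}
Put $\theta(y):=\varepsilon\psi((y-1)/\varepsilon)$ for $0\le y\le\ell/2$, where $\ell/2$ is the point at which this expression reaches $\pi$. Extend $\theta$ by $\theta(-y)=-\theta(y)$ and $\theta(y+\ell)=\theta(y)+2\pi$. The result is smooth, because $\theta$ vanishes near $0$ and is affine near $\ell/2$.

On $(1,1+\varepsilon)$ we have $-1<\theta<0$, and $|\theta'|<c$ by \eqref{E-psi}. On $(1+\varepsilon,\ell/2)$ the function $\theta$ increases from $0$ to $\pi$, with $\theta'>1\ge|c|$. By symmetry, (c) and (d) follow. Finally, let $f$ be a small multiple of a bump function which is positive exactly on $J$, and let $k$ be a positive function which decreases with non-zero derivative on $[1,\ell-1]$ and recovers on $J$.
\end{proof}

We use this value of $\ell$ in the definition of $\M$. For a covector $\alpha$ write
$$p:=\alpha(\partial_y),\qquad q:=\alpha(\partial_t),\qquad \xi:=\alpha(X),\qquad \eta:=\alpha(Y),\qquad P:=q+fp.$$
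We define $g$ by its Hamiltonian
\begin{equation}\label{E-H}
H:=H_0+\tfrac12\eta^2+\xi\eta,\qquad H_0:=k\left(\tfrac12s^2p^2+c\,p\,\xi+\tfrac12P^2\right).
\end{equation}
The term $\xi\eta$ is a first integral which fixes the signature and has no influence on the evolution of $(y,t,p,q,\xi,\eta)$. Where $c=0$, the level sets of $y$ carry, up to constants, the left-invariant metric on $\mathrm{Sol}$ from \cite[Section 4.2]{AC}.

\begin{lemma}\label{LemMetric}
Formula \eqref{E-H} defines a smooth time-orientable Lorentzian metric $g$ on $\M$. Its geodesics satisfy
\begin{align}
\dot y&=k(s^2p+c\,\xi+fP), & \dot t&=kP, \label{E-base}\\
\dot x&=e^{-t}(kcp+\eta), & \dot v&=e^{t}(\xi+\eta), \label{E-fibre}\\
\dot\xi&=-\dot t\,\xi, & \dot\eta&=\dot t\,\eta, \label{E-xi}\\
\dot p&=-\frac{k'}{k}H_0-k(ss'p^2+c'p\,\xi+f'pP), & \dot q&=kc\,p\,\xi-\eta^2. \label{E-pq}
\end{align}
In particular, each of $\xi$ and $\eta$ vanishes either identically or nowhere along a geodesic.

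Let $\gamma$ be weakly closed with multiplier $\lambda$ and $\xi\neq0$, and put $\Delta:=\int_\gamma dt$. Then $\lambda=e^{-\Delta}$. If in addition $\lambda\neq1$, then $\eta\equiv0$ and $H_0\equiv0$.
\end{lemma}

\begin{proof}
We have
$$2H=kP^2+(\xi+\eta)^2+\left(ks^2p^2+2kc\,p\,\xi-\xi^2\right).$$
The last bracket is a quadratic form in $(p,\xi)$ with determinant $-ks^2-k^2c^2<0$. So $g$ is Lorentzian. The covector field with $p=q=0$, $\xi=1$ and $\eta=-1$ has $2H=-1$, which gives a time orientation.

In canonical coordinates on $T^*\R^4$ we have $\xi=e^{-t}p_x$ and $\eta=e^tp_v$, and $p_x,p_v$ are conserved. This gives \eqref{E-xi}. The other formulas are Hamilton's equations, where we use
$$\dot q=-\partial_tH=\xi\,\partial_\xi H-\eta\,\partial_\eta H=\xi(kcp+\eta)-\eta(\eta+\xi).$$

By \eqref{E-xi} we have $\xi(1)=e^{-\Delta}\xi(0)$ and $\eta(1)=e^{\Delta}\eta(0)$. Thus $\lambda=e^{-\Delta}$. If $\eta\neq0$, then also $\lambda=e^\Delta$, so that $\lambda=1$. Hence $\lambda\ne1$ implies $\eta\equiv0$, and then $H_0=H=0$ because $\gamma$ is light-like.
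\end{proof}

We call the level sets of $y$ over the five points of Lemma~\ref{LemFunctions}(c) the \textit{walls}, and the five components of their complement the \textit{slabs}. On a wall we have $s=f=0$ and $c=\pm1$. Moreover $k'<0$ there, and $f'=0$ because $f\ge0$.

\begin{lemma}\label{LemConfine}
The walls are totally geodesic, and the vectors tangent to a wall are those with $\xi=0$. A weakly closed geodesic is contained either in a wall or in a slab.
\end{lemma}

\begin{proof}
On the wall $\{y=y_0\}$, equation \eqref{E-base} reads $\dot y=kc\,\xi$. This identifies the tangent vectors. Along a geodesic with $\xi\equiv0$ we have $\dot y=k(s^2p+fP)$. Since $s$ and $f$ vanish at $y_0$, this gives $|\dot y|\le C|y-y_0|$ on compact parameter intervals. If such a geodesic meets the wall, it therefore stays in it by Gronwall's inequality. This proves the first assertion, and the second one in the case $\xi\equiv0$.

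Now let $\gamma$ be weakly closed with $\xi\neq0$. Reversing its direction if necessary, we may assume $\xi>0$. Then $\gamma$ meets the walls transversally. It crosses those with $c=1$ only with $\dot y>0$, and the one with $c=-1$ only with $\dot y<0$. Let $n$ be the degree of $y\circ\gamma$ as a loop in $\R/\ell\Z$. Counting preimages, we see that $\gamma$ crosses each wall of the first kind exactly $n$ times and the last wall exactly $-n$ times. Hence $n=0$, and $\gamma$ meets no wall.
\end{proof}

Inside a wall the comparison with Riemannian geometry applies.

\begin{lemma}\label{LemWall}
No wall contains a weakly closed geodesic.
\end{lemma}

\begin{proof}
Let $L\cong\R^3\ni(t,x,v)$ be the universal cover of a wall. By \eqref{E-base} and \eqref{E-fibre}, a vector tangent to $L$ has the form $kq\,\partial_t+\eta Y+(kcp+\eta)X$, and its square is $2H=kq^2+\eta^2$. Hence
$$g|_L=k^{-1}dt^2+e^{-2t}dv^2,$$
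where $k$ is now a constant. So $L$ is light-like with $V=\partial_x$, the screen $\ker dx$ is horizontal and integrable, and $Q=\{(t,v)\}$ is a hyperbolic plane. In the upper half-plane model with height $e^t$, the deck transformations act on $Q$ by
\begin{equation}\label{E-deck}
(t,v)\mapsto(t+jT,\;e^{jT}v+v_0),\qquad j\in\Z.
\end{equation}

Suppose that $\gamma$ is a weakly closed geodesic in the wall. If it is light-like, then it is tangent to $X$, which contradicts Lemma~\ref{LemLines}. Otherwise $\lambda=1$. By Lemma~\ref{LemScreen}, a lift of $\gamma$ projects to a geodesic of $Q$, and this geodesic is translated non-trivially along itself by a map \eqref{E-deck}. For $j=0$ that map is parabolic or the identity and translates no geodesic. For $j\neq0$ its axis is a vertical line. So $v$ is constant and $\dot t\neq0$, that is, $\eta=0$ and $q\neq0$.

It remains to look at the drift along $V$. By \eqref{E-fibre} and \eqref{E-pq}, the equation $\ddot x=-\mathcal B(\dot\gamma,\dot\gamma)$ takes the form
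$$\frac{d}{d\tau}\left(e^t\dot x\right)=kc\,\dot p=-\tfrac12\,c\,kk'q^2\neq0,$$
where $\tau$ is the affine parameter. But $e^t\dot x$ is the $X$-component of $\dot\gamma$, which takes the same value at $\tau=0$ and at $\tau=1$. This is a contradiction.
\end{proof}

Along a weakly closed geodesic in a slab, $y$ is a real-valued function with $y(1)=y(0)$. We begin with the slab over $J$, the only place where $k$ increases. It is foliated by light-like hypersurfaces which spiral from one wall to the next.

\begin{lemma}\label{LemSpiral}
The slab $\{y\in J\}$ contains no weakly closed geodesic.
\end{lemma}

\begin{proof}
In this slab we have $s=0$, $c=1$ and $f>0$. Thus
$$H_0=k\left(p\,\xi+\tfrac12P^2\right),\qquad \dot y=k(\xi+fP)=k\xi+f\dot t.$$
Let $\gamma$ be weakly closed. Dividing the second equation by $f$ and integrating gives
\begin{equation}\label{E-Delta}
\Delta=\int_\gamma dt=-\int_0^1\frac{k\xi}{f}\,d\tau.
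\end{equation}

Suppose first that $\xi\equiv0$. Then $\Delta=0$ and $2H=kP^2+\eta^2$. If $H=0$, then $\gamma$ is tangent to $X$, contradicting Lemma~\ref{LemLines}. If $H>0$, then $\lambda=1$, and $\dot q=-\eta^2$ forces $\eta\equiv0$. Now $kP^2=2H>0$, so $\dot t=kP$ has no zero. This contradicts $\Delta=0$.

Suppose next that $\xi\neq0$. Then $\Delta\neq0$ by \eqref{E-Delta}, so Lemma~\ref{LemMetric} gives $\eta\equiv0$ and $p\,\xi=-\frac12P^2$. At a maximum of $y$ we have $\xi=-fP$, hence $P\ne0$ and $p=P/(2f)$. At that point \eqref{E-xi} and \eqref{E-pq} become
$$\dot\xi=kfP^2,\qquad\dot q=-\tfrac12kP^2,\qquad f\dot p=-\tfrac12kf'P^2.$$
Since $\dot y=0$ there, we obtain
$$\ddot y=k\left(\dot\xi+f(\dot q+f\dot p)\right)=\tfrac12k^2fP^2\,(1-f')>0$$
by Lemma~\ref{LemFunctions}(a). This is impossible at a maximum.
\end{proof}

The remaining slabs are the heart of the construction. Two of them connect walls which are crossed in opposite directions, and the condition $|\theta'|\neq|c|$ is what allows this change of direction without creating a light-like geodesic with closed image.

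\begin{proposition}\label{PropSlab}
Let $I$ be one of the four intervals in Lemma~\ref{LemFunctions}(d). Then the slab $\{y\in I\}$ contains no weakly closed geodesic.
\end{proposition}

\begin{proof}
On $I$ we have $f=0$, $P=q$, $s\neq0$ and $k'<0$. Suppose that $\gamma$ is a weakly closed geodesic in the slab. We will show that $\gamma$ is light-like and that $\ddot y$ has the same non-zero sign at all critical points of $y$ along $\gamma$.

\textbf{Step 1.} \textit{The momentum $p$ has no zero.} By \eqref{E-pq},
$$\dot p=-\tfrac12k'q^2+\varphi\,p,\qquad\text{where }\ \varphi:=-\tfrac12(ks^2)'p-(kc)'\xi.$$
So the function $p(\tau)\exp(-\int_0^\tau\varphi)$ is non-decreasing on $[0,1]$. Since $p(1)=\lambda p(0)$, it follows that $p$ vanishes either nowhere or identically.

If $p\equiv0$, the same equation gives $q\equiv0$, and then $\dot q=-\eta^2$ gives $\eta\equiv0$. Hence $\dot t=0$, and $\xi$ is a constant, which is non-zero because $\dot\gamma\ne0$. Now $\dot y=k(y)c(y)\xi$ is an autonomous scalar equation, so $y(1)=y(0)$ implies that $y$ is constant and $c=0$. By \eqref{E-fibre} we get $\dot\gamma=\xi Y$, which contradicts Lemma~\ref{LemLines}.

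\textbf{Step 2.} \textit{We have $c\,p\,\xi<0$ along all of $\gamma$.} At a critical point of $y$, equation \eqref{E-base} gives
\begin{equation}\label{E-turn}
c\,\xi=-s^2p,\qquad\text{and hence}\qquad c\,p\,\xi=-s^2p^2<0.
\end{equation}
In particular $\xi\neq0$, so the sign of $p\,\xi$ is constant along $\gamma$. Thus $c$ has one and the same non-zero sign at the minimum and at the maximum of $y$. By Lemma~\ref{LemFunctions}(d) it has this sign on the whole range $I_\gamma\subset I$ of $y\circ\gamma$, and the claim follows.

\textbf{Step 3.} \textit{The momentum $q$ has no zero, and $H_0\equiv0$.} By Step 2 we have $\dot q=kc\,p\,\xi-\eta^2<0$. So $q(1)<q(0)$, while $q(1)=\lambda q(0)$. This shows that $\lambda\neq1$, and that $q(0)$ and $q(1)$ are non-zero and of the same sign. Being monotone, $q$ has no zero. Lemma~\ref{LemMetric} now gives $H_0\equiv0$.

\textbf{Step 4.} By Steps 1 and 3, the sign $\delta\in\{\pm1\}$ of $q/(sp)$ is constant along $\gamma$. Consider a critical point of $y$. Inserting \eqref{E-turn} into $H_0=0$ gives $q^2=s^2p^2$, that is, $q=\delta sp$. Using $H_0=0$, $s'=c\theta'$, $c'=-s\theta'$ and \eqref{E-turn}, we get at that point
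$$\dot p=-k\theta'\left(sc\,p^2-s\,p\,\xi\right)=-\frac{k\theta's\,p^2}{c},\qquad c\,\dot\xi=-kq\,c\,\xi=\delta ks^3p^2.$$
Since $\dot y=0$ there, it follows that
\begin{equation}\label{E-ydd}
\ddot y=k\left(s^2\dot p+c\,\dot\xi\right)=k^2p^2\cdot s^3\left(\delta-\frac{\theta'}{c}\right).
\end{equation}
The function $s^3(\delta-\theta'/c)$ of $y$ is continuous on the interval $I_\gamma$ by Step 2, and it has no zero there by Lemma~\ref{LemFunctions}(d). Hence $\ddot y$ is non-zero and has the same sign at the maximum and at the minimum of $y$. This is the desired contradiction.
\end{proof}

\section{Proof of the Main Theorem}\label{SecProof}

We start with part \textit{(i)}. Let $g$ be the metric \eqref{E-H} on $\M\cong\T^3_A\times S^1$. It is smooth, Lorentzian and time-orientable by Lemma~\ref{LemMetric}. By Lemma~\ref{LemConfine}, a weakly closed geodesic would lie in a wall or in a slab. The walls are excluded by Lemma~\ref{LemWall}, the slab over $J$ by Lemma~\ref{LemSpiral}, and the other four slabs by Proposition~\ref{PropSlab}. This proves \textit{(i)}.

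To see that $g$ is incomplete, start a geodesic in the region $\{c<0\}$, where $f=0$, with $\eta=0$, $H=0$ and $q<0$. While it remains in this region we have
$$\dot q=kc\,p\,\xi=-\tfrac12k(s^2p^2+q^2)\le-\tfrac12(\min k)\,q^2.$$
So $q$ stays negative and $c\,p\,\xi$ stays away from zero. Hence the geodesic never reaches $\{c=0\}$, and $q$ tends to $-\infty$ unless the geodesic ends earlier. In either case it ends at a finite parameter value.

\medskip
We turn to part \textit{(ii)}, where we may assume that $G$ is simply connected. If its Lie algebra $\mathfrak g$ has a non-trivial centre, then $\Gamma\backslash G$ has a closed geodesic for every left-invariant semi-Riemannian metric \cite[Corollary 3.2]{AC}. So assume that the centre is trivial.

A non-solvable Lie algebra of dimension four is the direct sum of a simple algebra and $\R$, so $\mathfrak g$ is solvable. It is not nilpotent, and it is unimodular because $G$ has a lattice. Let $\mathfrak n$ be its nilradical, which contains $[\mathfrak g,\mathfrak g]$ and its own centralizer. If $\dim\mathfrak n\le2$, then $\mathfrak n$ is abelian and $\mathfrak g/\mathfrak n$ embeds as an abelian subalgebra of $\mathfrak{sl}(\mathfrak n)$, which is impossible for dimensional reasons. If $\mathfrak n$ is the Heisenberg algebra, then its centre is annihilated by all traceless derivations and is therefore central in $\mathfrak g$. Hence $\mathfrak n=\R^3$ and
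$$G=\R\times\R^3,\qquad (t,z)(t_1,z_1)=(t+t_1,\,z+e^{tD}z_1),$$
where $D$ is traceless and invertible.

By Mostow's theorem, a lattice in a connected solvable Lie group meets the nilradical in a lattice and has discrete image in the quotient \cite[Chapter III]{Ra}. So $\Lambda:=\Gamma\cap\R^3$ is a lattice, and $\Gamma$ contains an element $(T,z_1)$ with $T>0$. The matrix $B:=e^{TD}$ preserves $\Lambda$. Since $D$ is traceless and invertible, none of its eigenvalues has real part zero. Thus the characteristic polynomial of $B$ is an integral cubic with constant term $-1$ and without the roots $\pm1$. It is therefore irreducible, and $D$ has three distinct eigenvalues.

Suppose that $U$ is a left-invariant vector field with $dt(U)=1$ whose integral curves are geodesics up to parametrization. Its time-$T$ flow maps $(0,z)$ to $(T,z+w)$, with $w$ independent of $z$. As $B-1$ is invertible, we can choose $z$ with $z+w=z_1+Bz$. The corresponding integral curve closes up in $\Gamma\backslash G$ and yields a weakly closed geodesic. We now distinguish three cases.

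If $\grad t$ is not light-like, we take $U$ proportional to $\grad t$. This field is left-invariant and has constant length, so it is geodesic.

Otherwise $\grad t$ is the left-invariant field of a vector $N\in\R^3\setminus\{0\}$. The metric induces on $\R^3$ a positive semi-definite form $g_0$ with kernel $\R N$, and the Hamiltonian is
$$H=q\,\mu(N)+\tfrac12Q(\mu),\qquad \mu=m\circ e^{tD}.$$
Here $q$ and $m$ are the momenta conjugate to $t$ and $z$, the covector $m$ is conserved, and $Q$ is a quadratic form. Suppose that some real covector $m$ satisfies $m\circ D=\rho\,m$ and $m(N)\neq0$. Along a light-like geodesic with this $m$, both $\mu=e^{\rho t}m$ and $q=-Q(\mu)/(2\mu(N))$ are constant multiples of $e^{\rho t}$, and $\dot t=\mu(N)\neq0$. So the geodesic is tangent to a left-invariant field $U$ as above.

In the remaining case all real eigencovectors of $D$ vanish on $N$. Then $D$ has one real eigenvalue $\rho\neq0$ and two non-real ones with real part $-\rho/2$, and $N$ lies in the invariant plane $E$ of the latter. Choose $z\in\Lambda$ with a non-zero component in $E$. Translation by $z$ is generated by a Killing field on $G$ whose square is the function
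$$F(t)=g_0\left(e^{-tD}z,\,e^{-tD}z\right).$$
Let $\rho t\to+\infty$. The component of $e^{-tD}z$ on the real eigenline tends to zero, while its component in $E$ rotates and grows like $e^{\rho t/2}$. Along the arithmetic progression of values of $t$ for which this component is parallel to $N$, we have $F\to0$. Halfway between these values we have $F\to\infty$. Hence $F$ has a critical point $t_0$. An orbit of a Killing field through a critical point of its square is a geodesic. So $\tau\mapsto(t_0,\tau z)$ is a geodesic, and it is closed in $\Gamma\backslash G$ because $z\in\Lambda$. This completes the proof.
\hfill$\Box$

\end{document}
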